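\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\title{The Nonabelian Hodge Correspondence for Moduli Stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Hod}{\mathrm{Hod}}
\newcommand{\Bet}{\mathrm{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
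\DeclareMathOperator{\Ad}{Ad}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
  Let $X$ be a smooth complex projective variety and $G$ a connected
  reductive group. We prove that the moduli stack of semistable
  $G$-Higgs bundles on $X$ with vanishing Chern classes is
  real-analytically isomorphic to the moduli stack of $G$-local
  systems. The induced map of moduli spaces can be taken arbitrarily
  close to the nonabelian Hodge homeomorphism. We also prove that it
  can never be equal to that homeomorphism if $b_1(X)>0$ and $G$ is
  not a torus. These results answer questions of Davison and of
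  Simpson.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $X$ be a connected smooth complex projective variety with a base
point $o$, and let $G$ be a connected complex reductive group. A
$G$-Higgs bundle on $X$ is a holomorphic principal $G$-bundle $P$ with
a holomorphic $1$-form $\Phi$, valued in the adjoint bundle, such that
$[\Phi,\Phi]=0$. In this paper, the words semistable and polystable
always include the vanishing of the rational Chern classes. In
\cite{Sim94a,Sim94b}, Simpson constructed a scheme $R_\Dol$ of
semistable $G$-Higgs bundles with a frame at $o$. Its topological
counterpart is $R_\Bet=\Hom(\pi_1(X,o),G)$. The group $G$ acts on both
schemes, and the Dolbeault and Betti moduli stacks and moduli spaces
are
\[
  [R_\Dol/G]\to M_\Dol=R_\Dol\sslash G,\qquad
  [R_\Bet/G]\to M_\Bet=R_\Bet\sslash G.
\]
The nonabelian Hodge correspondence of Hitchin, Donaldson, Corlette and
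Simpson \cite{Hit,Don,Cor,Sim88,Sim94b} is a homeomorphism
\[
  \Psi\colon M_\Dol\xrightarrow{\ \sim\ }M_\Bet.
\]

The moduli spaces see only polystable Higgs bundles and reductive
representations, and they forget automorphisms. It is the stacks that
play the role of the nonabelian cohomology of $X$, and one would like
to compare them. The equivalence of categories in \cite{Sim92} gives
an equivariant bijection $R_\Dol\to R_\Bet$, but Simpson showed that
it is not continuous \cite[pp.~38--39]{Sim94b}. He raised the problem
of comparing the non-Hausdorff orbit spaces, and in \cite[\S2]{Sim97}
he asked whether there is a natural homeomorphism of stacks that
induces $\Psi$. Davison \cite[\S1.2]{Dav} asked whether the two
topological stacks are isomorphic at all. This has been open even for
curves and $G=GL_n$ (see also \cite[\S1.1]{AR}). Our main result is a
positive answer to Davison's question in every dimension and for every
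group.
\begin{theoremintro}\label{thm:main}
  There is a $G$-equivariant isomorphism of real-analytic spaces
  $R_\Dol\cong R_\Bet$. In particular, $[R_\Dol/G]$ and $[R_\Bet/G]$
  are isomorphic as real-analytic stacks and as topological stacks.
\end{theoremintro}

To relate this isomorphism to $\Psi$, we use Deligne's
$\lambda$-connections \cite[\S4]{Sim97}. The framed semistable
$\lambda$-connections form a $G$-scheme $R_\Hod$ over the affine line,
with a quotient $\pi\colon R_\Hod\to M_\Hod$. The fiber of $R_\Hod$
over $\lambda=0$ is $R_\Dol$. The fiber over $\lambda=1$ is the scheme
$R_\dR$ of framed flat bundles, which monodromy identifies with
$R_\Bet$ as a complex $G$-space. Through each point $m\in M_\Dol$
passes a holomorphic section $\lambda\mapsto\sigma_\lambda(m)$ of
$M_\Hod\to\C$, called a \emph{twistor line}. These sections trivialize
$M_\Hod$ topologically, and $\sigma_1=\Psi$. Theorem~\ref{thm:main} is
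the case $\lambda=1$ of the following statement.
\begin{theoremintro}\label{thm:hodge}
  Let $\sU$ be any neighborhood of the diagonal in
  $M_\Dol\times M_\Dol$. There are real-analytic isomorphisms over
  $\C$,
  \[
    F\colon R_\Dol\times\C\to R_\Hod,\qquad
    f\colon M_\Dol\times\C\to M_\Hod,
  \]
  equal to the identity at $\lambda=0$, such that for all
  $\lambda\in\C$ and $m\in M_\Dol$:
  \begin{enumerate}
  \item $F$ is $G$-equivariant, and $\pi F_\lambda=f_\lambda\pi$.
  \item The pair $(m,\sigma_\lambda^{-1}f_\lambda(m))$ lies in $\sU$.
  \item $F_\lambda\colon\pi^{-1}(m)\to\pi^{-1}(f_\lambda(m))$ is an
    algebraic isomorphism of affine $G$-varieties.
  \end{enumerate}
\end{theoremintro}
Thus $t\mapsto\Psi\sigma_t^{-1}f_t$ is an arbitrarily small isotopy
from $\Psi$ to a map that lifts to the stacks. The isotopy cannot be
dispensed with, so that Simpson's question has a negative answer.
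\begin{theoremintro}\label{thm:nolift}
  Suppose that $b_1(X)>0$ and that $G$ is not a torus. Then no
  homeomorphism of orbit spaces $R_\Dol/G\to R_\Bet/G$ induces
  $\Psi$. Consequently, no isomorphism of topological stacks induces
  $\Psi$.
\end{theoremintro}
The map $F_1$ depends on choices, but its equivariant isotopy class
does not. This gives the following consequences, the second of which
answers \cite[Question 1.1]{Hen}.
\begin{corollaryintro}\label{cor:intro}\
  \begin{enumerate}
  \item The orbit spaces $R_\Dol/G$ and $R_\Bet/G$ are homeomorphic.
  \item With any coefficients, there are canonical isomorphisms
    \[
      H^*_G(R_\Dol)\cong H^*_G(R_\Bet),\qquad
      H_*^{\mathrm{BM},G}(R_\Dol)\cong H_*^{\mathrm{BM},G}(R_\Bet).
    \]
    The first is natural in $(X,o)$ and in $G$.
  \item $M_\Dol$ and $M_\Bet$ are isomorphic as real-analytic spaces.
  \end{enumerate}
\end{corollaryintro}
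Even (3) does not follow from the classical correspondence, since
$\Psi$ need not be differentiable at singular points
(Remark~\ref{rem:nondiff}).

The closest earlier results concern curves and $G=GL_n$. In that case,
the rational Borel--Moore homologies of the two stacks were identified
by Davison \cite{Dav} in genus at most one, and by Davison, Hennecart
and Schlegel Mejia \cite{DHS} in all genera. Hennecart \cite{Hen}
matched the Hall algebra products, which we do not consider
here. These proofs use cohomological Donaldson--Thomas theory and do
not produce a map of stacks. Azam and Rayan \cite{AR} obtain an
equivalence between certain substacks of diffeological moduli stacks
on a compact K\"ahler manifold. For curves, Felisetti and Mauri
\cite{FM} lift $\Psi$, up to isotopy, to a diffeomorphism between
resolutions of the moduli spaces.

The plan of the proof of Theorem~\ref{thm:hodge} is as follows. The
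velocities of the twistor lines form a continuous vector field $\tau$
on $M_\Hod$. At each single point, the value of $\tau$ is induced by a
$G$-invariant algebraic vector field on an open subset of $R_\Hod$. We
combine these fields into a real-analytic one whose projection is close
to $\tau$, and $F$ is its flow. Two difficulties arise. First, a vector
field that is only continuous may have many integral curves through a
point, and then the flows of nearby fields are not under control. We
exclude this by a Harnack inequality for twistor lines near a singular
point (Proposition~\ref{prop:harnack}). In
Section~\ref{sec:twistor}, it is used to show that approximate twistor
lines stay close to true ones, and hence do not escape to
infinity. Second, the fibers of $\pi$ are not compact. In
Section~\ref{sec:gluing} we show that the flow along them is governed
by a linear differential equation. Theorem~\ref{thm:nolift} is proved
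in Section~\ref{sec:nolift}. Its proof starts from the kind of family
used in Simpson's counterexample.

The local input is a Kuranishi model along a twistor line, constructed
in Section~\ref{sec:kuranishi}. On a Riemann surface, Fan \cite{Fan}
constructed $M_\Dol$ from such models and identified them with
quotients of quadratic cones. The quadratic description goes back to
Goldman and Millson \cite{GM} and Simpson \cite[\S10]{Sim94b}, and
Simpson proved that $M_\Hod$ is formally a product along each twistor
line \cite[\S9]{Sim97}. Proposition~\ref{prop:chart} is a convergent
form of these results, and we include its proof because we need the
explicit charts. The idea of trivializing a locally trivial family of
singular varieties by a real-analytic vector field was used, for
compact varieties, by Amerik and Verbitsky \cite{AV}.

Finally, schemes in this paper are of finite type over $\C$, and they
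carry the classical topology unless we speak of affine or Zariski open
sets. They need not be reduced. If a complex space is locally defined
by an ideal $\mathscr I$, its complex-valued real-analytic functions
are those of the ambient space modulo $\mathscr I$ and
$\overline{\mathscr I}$. The maps $F$ and $f$ respect these possibly
nonreduced structures. In Theorem~\ref{thm:hodge}(3), the fibers are
taken with their reduced structure.

\section{Harmonic bundles and deformation complexes}\label{sec:complexes}
Fix a K\"ahler form $\omega_X$ in an ample class, and an embedding
$G\subset GL_n(\C)$ such that $K=G\cap U(n)$ is a maximal compact
subgroup. For a smooth principal $G$-bundle $P$, let $E$ be the
associated vector bundle and $\g_P\subset\End E$ the adjoint bundle. A
\emph{$\lambda$-connection} on $P$ is an operator
\[
  D=\bar\partial_A+\lambda\partial_A+a\qquad\text{with}\qquad D^2=0,
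\]
where $A$ is a connection on $P$ and $a\in\Omega^1(\g_P)$. Its
$(0,1)$-part is a holomorphic structure, and its $(1,0)$-part is an
integrable holomorphic $\lambda$-connection. We call $D$ semistable or
polystable if $(E,D)$ is. For $\lambda\neq0$, semistability is
automatic.

A \emph{harmonic bundle} consists of a principal $K$-bundle $P_K$, a
connection $A$ on it, and a form $\Phi\in\Omega^{1,0}(\g_P)$, where
$P=P_K\times^KG$, such that
\[
  D_\lambda=D''+\lambda D',\qquad D''=\bar\partial_A+\Phi,\qquad
  D'=\partial_A+\Phi^*,
\]
satisfies $D_\lambda^2=0$ for every $\lambda$. Let $\sN$ be the set of
isomorphism classes of harmonic bundles, with the quotient of the
$C^\infty$-topology. From now on we write $R=R_\Hod$ and $M=M_\Hod$,
and $R_\lambda$, $M_\lambda$ for their fibers. We will use the
following known results.
\begin{theorem}\label{thm:known}\
  \begin{enumerate}
  \item \textup{(\cite[\S\S4--5]{Sim94a}, \cite[\S9]{Sim94b},
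      \cite[\S4]{Sim97})} The scheme $R$ represents families of framed
    semistable $\lambda$-connections, both over schemes and over
    complex spaces. Semistability is an open condition. The map
    $\pi\colon R\to M$ is a good quotient, $M$ is quasi-projective,
    and the closed orbits are the polystable ones.
  \item \textup{(\cite{Cor,Sim88}, \cite[\S\S7, 9]{Sim94b})} The
    operators $D_0$ and $D_1$ of a harmonic bundle are polystable, and
    they define homeomorphisms $\sN\to M_0$ and $\sN\to M_1$.
    Monodromy gives a $G$-equivariant biholomorphism
    $R_1\cong R_\Bet$.
  \item \textup{(\cite[Theorem 1.1]{Moc})} For $G=GL_n$ and
    $\lambda\neq0$, a $\lambda$-connection is polystable if and only
    if it is the operator $D_\lambda$ of a harmonic bundle.
  \end{enumerate}
\end{theorem}
We identify $\sN$ with $M_0=M_\Dol$ and define
\[
  \sigma\colon M_0\times\C\to M,\qquad
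  \sigma(m,\lambda)=\sigma_\lambda(m)=[P,D_\lambda].
\]

Fix a harmonic bundle $m$. On forms with values in any associated
vector bundle, we have the K\"ahler identities \cite[\S2]{Sim92}
\[
  (D'')^*=-i[\Lambda,D'],\qquad (D')^*=i[\Lambda,D''].
\]
It follows that $D'$ anticommutes with $(D'')^*$, and that $D'$ and
$D''$ have the same Laplacian $\Delta$. For a section $u$ we obtain
\begin{equation}\label{eq:laplace}
  (D'')^*D_\lambda u=\Delta u,\qquad\text{and hence}\qquad
  D_\lambda u=0\ \Longrightarrow\ D'u=D''u=0.
\end{equation}
The deformation complex of $D_\lambda$ is $(\Omega^\bullet,D_\lambda)$,
where $\Omega^j=\Omega^j(\g_P)$. We write $\bH^j$ for the kernel of
$\Delta$ on $\Omega^j$, $H$ for the harmonic projection, and $\Gamma$
for the Green operator. The spaces $\bH^j$ carry the $L^2$-norm
$|\cdot|$.

For an $\End E$-valued form $b$ of type $(p,q)$, put
$b^\dagger=(-1)^qb^*$. This defines an antilinear isometry that
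preserves $\Omega^j$. Since $[a,b]^*=-[a^*,b^*]$, we have
\[
  (D''b)^\dagger=-D'(b^\dagger),\qquad (D'b)^\dagger=D''(b^\dagger).
\]
Hence $\dagger$ commutes with $\Delta$, and
$(D')^*(b^\dagger)=-((D'')^*b)^\dagger$. On $1$-forms
$b^{\dagger\dagger}=-b$, so that $b^\dagger$ is orthogonal to $b$. For
$a,b\in\Omega^1$, the K\"ahler identities and the definition of the
$L^2$-product give
\begin{gather}
  \Lambda(D'b+D''b^\dagger)=i\bigl((D'')^*b+((D'')^*b)^*\bigr),
  \label{eq:real}\\
  \langle a,b\rangle=i\int_X\Lambda\tr(a\wedge b^\dagger).
  \label{eq:product}
\end{gather}

Let $S$ be the group of automorphisms of $(P,D_\lambda)$. By
\eqref{eq:laplace}, applied to $\End E$, it consists of the harmonic
automorphisms of $P$. So it does not depend on $\lambda$, it is stable
under $s\mapsto s^*$, and its Lie algebra is $\bH^0$. A frame
$\phi\in(P_K)_o$ identifies $S$ with the centralizer in $G$ of the
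monodromy of $D_1$. Being self-adjoint, this algebraic group is the
complexification of $S\cap K$. It commutes with $D'$, $D''$ and
$\Lambda$, and therefore also with $(D'')^*$, $\Delta$, $H$ and
$\Gamma$.

Choose homogeneous generators $I_j$ of $\C[\bH^1]^S$, of degrees
$d_j>0$, and put
\[
  |x|_S=\max_j|I_j(x)|^{1/d_j}\qquad(x\in\bH^1),
\]
with $|x|_S=0$ if all invariants are constant. This function descends
to $\bH^1\sslash S$, where it vanishes only at $[0]$. It is bounded
above by a multiple of $|x|$. We will need a reverse inequality.
\begin{lemma}\label{lem:kempfness}
  There is $c>0$ such that $|x|_S\geq c|x|$ for every $x\in\bH^1$ with
  $|H[x,x^\dagger]|\leq c|x|^2$.
\end{lemma}
\begin{proof}
  Suppose that $x\neq0$ and $H[x,x^\dagger]=0$. For $u\in\bH^0$, the
  form $u^*\omega_X$ is harmonic, so \eqref{eq:product} gives
  \[
    \langle[u,x],x\rangle=i\int_X\tr\bigl(u\,\Lambda[x,x^\dagger]\bigr)
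    =i\langle[x,x^\dagger],u^*\omega_X\rangle=0.
  \]
  By the Kempf--Ness theorem \cite{KN}, the orbit $Sx$ is closed. It
  is then separated from $0$ by an invariant, so $|x|_S>0$. Thus the
  continuous function $\max(|x|_S,|H[x,x^\dagger]|)$ is positive on
  the unit sphere. Take $c$ smaller than its minimum, and use
  homogeneity.
\end{proof}

\section{Kuranishi local models}\label{sec:kuranishi}
Throughout this section the harmonic bundle $m$ is fixed. We also fix
$k>\dim_\C X+1$, write $\|\cdot\|$ for the Sobolev $L^2_k$-norm, and
indicate Sobolev completions by subscripts. Let $Q\subset\bH^1$ be the
subscheme defined by the quadratic equation $H[x,x]=0$.

\subsection{Kuranishi maps}
We first show that a single slice and a single Kuranishi map serve for
all values of $\lambda$. In the next two lemmas, the \emph{formal
  setting} means that forms have coefficients in the maximal ideal
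$\m$ of an Artin local $\C$-algebra, and that $\lambda$ is an element
of this algebra.
\begin{lemma}\label{lem:slice}
  The map
  \[
    T_\lambda\colon(\bH^0)^\perp_{k+1}\times(\ker(D'')^*)_k\to\Omega^1_k,
    \qquad T_\lambda(u,a)=e^u(D_\lambda+a)e^{-u}-D_\lambda,
  \]
  has a Lipschitz local inverse at $0$, uniformly for bounded
  $\lambda$. In the formal setting, $T_\lambda$ is a bijection on
  smooth forms.
\end{lemma}
\begin{proof}
  The derivative at $0$ is $(u,a)\mapsto a-D_\lambda u$. By
  \eqref{eq:laplace}, the equation $a-D_\lambda u=b$ has the unique
  solution $u=-\Gamma(D'')^*b$, $a=b+D_\lambda u$. Now apply the
  inverse function theorem with parameters. In the formal setting, use
  induction on the powers of $\m$.
\end{proof}

\begin{lemma}\label{lem:kuranishi}
  There are a ball $B\subset\bH^1$ around $0$ and an $S$-equivariant
  holomorphic map $\alpha\colon SB\to\Omega^1$, with $\alpha(0)=0$,
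  $H\alpha(x)=x$ and $(D'')^*\alpha(x)=0$, such that for every
  $\lambda$:
  \begin{enumerate}
  \item $(D_\lambda+\alpha)^2$ vanishes modulo the ideal of $Q$.
  \item If $a\in\Omega^1_k$ is small, $(D'')^*a=0$ and
    $(D_\lambda+a)^2=0$, then $x=Ha$ lies in $Q$ and
    $a=\alpha(x)$. The same holds in the formal setting.
  \end{enumerate}
\end{lemma}
\begin{proof}
  For small $x$, the equation
  \begin{equation}\label{eq:kuranishi}
    \alpha=x-\tfrac12(D'')^*\Gamma[\alpha,\alpha]
  \end{equation}
  has a unique small solution $\alpha(x)\in\Omega^1_k$, holomorphic in
  $x$. Since $(D'')^*\Gamma$ gains one derivative, $\alpha$ is
  holomorphic into every Sobolev space. Its homogeneous Taylor terms
  are
  \[
    \alpha_1=x,\qquad
    \alpha_j=-\tfrac12(D'')^*\Gamma\sum_{0<i<j}[\alpha_i,\alpha_{j-i}].
  \]
  They are $S$-equivariant, so the series extends $\alpha$
  equivariantly from a ball $B$ to $SB$. The derivation $D'$ kills
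  $x$ and anticommutes with $(D'')^*\Gamma$. By induction,
  $D'\alpha=0$. As $\alpha-x$ has no harmonic part, it equals $D'v$
  for some $v\in\Omega^0$. Hence
  $[\alpha,\alpha]-[x,x]=D'[v,\alpha+x]$, and
  \begin{equation}\label{eq:quadratic}
    H[\alpha,\alpha]=H[x,x].
  \end{equation}
  Because $D'\alpha=0$, the curvature of $D_\lambda+\alpha$ is
  $\Theta=D''\alpha+\frac12[\alpha,\alpha]$ for every $\lambda$. The
  Hodge decomposition of $[\alpha,\alpha]$ and the Jacobi identity
  give
  \[
    \Theta=\tfrac12H[x,x]+(D'')^*\Gamma[D''\alpha,\alpha]
    =\tfrac12H[x,x]+(D'')^*\Gamma[\Theta,\alpha].
  \]
  If $B$ is small, the operator $1-(D'')^*\Gamma[\,\cdot\,,\alpha(x)]$
  has an inverse that is holomorphic in $x\in B$. This proves (1) on
  $B$, and then on $SB$ by equivariance.

  In (2) we have $D''a+\lambda D'a+\frac12[a,a]=0$. Apply
  $(D'')^*$. Since $(D'')^*D'a=-D'(D'')^*a=0$, we get
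  $\Delta a=-\frac12(D'')^*[a,a]$. So $a$ solves \eqref{eq:kuranishi},
  and $a=\alpha(x)$ by uniqueness, which also holds in the formal
  setting. Applying $H$ instead, and using \eqref{eq:quadratic}, we
  get $H[x,x]=0$.
\end{proof}

\subsection{Charts along a twistor line}
Shrink $B$ so that $D''+\alpha(x)$ is semistable for $x\in Q\cap B$.
The complement of $SB$ is closed, invariant and does not contain $0$,
so its image in $\bH^1\sslash S$ is closed and misses $[0]$. Hence,
for small $r_0>0$, the saturated Stein open set
\[
  Z=\{x\in Q\colon |x|_S<r_0\}
\]
lies in $SB$. By Lemma~\ref{lem:kuranishi}(1) and the integrability
theorem for $\bar\partial$-operators with parameters in a complex
space (\cite{Miy}, \cite[Chapter IV]{FrM}), the operators
$D_\lambda+\alpha(x)$ form a holomorphic family of semistable
$\lambda$-connections over $Z\times\C$. Theorem~\ref{thm:known}(1)
gives a $G$-equivariant holomorphic map over $\C$,
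\[
  \kappa\colon(G\times^SZ)\times\C\to R,\qquad
  \kappa([g,x],\lambda)=(P,\,D_\lambda+\alpha(x),\,\phi g^{-1}).
\]
It induces a map $\bar\kappa\colon(Z\sslash S)\times\C\to M$ with
$\bar\kappa([0],\lambda)=\sigma(m,\lambda)$.

We recall Luna's fundamental lemma \cite{Lun} in its holomorphic form
\cite[\S5]{Sno}. Consider an equivariant holomorphic map of reduced
Stein $G$-spaces that sends a closed orbit bijectively onto a closed
orbit and is locally biholomorphic along it. Then the map is an
isomorphism between saturated neighborhoods of these orbits, and hence
induces a local isomorphism of the quotients.
\begin{proposition}\label{prop:chart}\
  \begin{enumerate}
  \item $\kappa$ is a local isomorphism of complex spaces at
    $([1,0],\lambda_0)$ for every $\lambda_0\in\C$.
  \item For every bounded open disc $\D\subset\C$, there is an open
    neighborhood $Y$ of $[0]$ in $Z\sslash S$ such that
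    $\bar\kappa\colon Y\times\D\to M$ is an open embedding of the
    reduced complex spaces.
  \end{enumerate}
\end{proposition}
\begin{proof}
  For (1), it is enough to check that $\kappa$ is bijective on points
  with values in an Artin local algebra, centered at the given
  point. Deformations of $P$ are smoothly trivial. So such points of
  $R$ are triples $(\lambda,a,g)$ with $\lambda\in\lambda_0+\m$,
  $a\in\Omega^1\otimes\m$, $(D_\lambda+a)^2=0$ and
  $g\in\exp(\g\otimes\m)$, modulo $\exp(\Omega^0\otimes\m)$. By
  Lemma~\ref{lem:slice}, every class has a representative with
  $(D'')^*a=0$. Every gauge transformation is a product $e^ue^s$ with
  $u\in(\bH^0)^\perp\otimes\m$ and $s\in\bH^0\otimes\m$, and $e^s$
  preserves $\ker(D'')^*$. If $e^ue^s$ relates two such
  representatives, the injectivity of $T_\lambda$ forces $u=0$. By
  Lemma~\ref{lem:kuranishi}, the points of $R$ are therefore the
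  triples $(\lambda,x,g)$, with $x$ a point of $Q$ centered at $0$,
  modulo $\exp(\bH^0\otimes\m)$. These are the points of the source of
  $\kappa$.

  The point $([1,0],\lambda_0)$ and its image both have closed orbit
  and stabilizer $S$. By the fundamental lemma, applied over an affine
  open subset of $M$, the map $\bar\kappa$ is an open embedding near
  $([0],\lambda_0)$. Since $\bar\kappa$ preserves $\lambda$, (2)
  follows by covering $\overline\D$ with finitely many small discs.
\end{proof}

\subsection{A Harnack inequality}
The twistor line of $m$ is horizontal in this chart, but the nearby
twistor lines in general are not. The next result says that each of
them keeps its distance from the twistor line of $m$, up to a uniform
factor.
\begin{proposition}\label{prop:harnack}
  For every bounded disc $\D$ there is $C\geq1$ with the following
  property. Given $\eps_0>0$, every $m'\in M_0$ sufficiently close to
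  $m$ admits a number $\eps\in[0,\eps_0]$ and points $x_\lambda\in Z$
  such that
  \[
    \sigma(m',\lambda)=\bar\kappa([x_\lambda],\lambda),\qquad
    C^{-1}\eps\leq|x_\lambda|_S\leq C\eps\qquad
    \text{for all }\lambda\in\D.
  \]
\end{proposition}
\begin{proof}
  By Theorem~\ref{thm:known}(2), $m'$ is represented by a pair
  $(A+a,\Phi+\varphi)$ on $P_K$ with $a$ and $\varphi$ as small as we
  wish. Put $b=a^{0,1}+\varphi$. Then
  $b^\dagger=a^{1,0}+\varphi^*$, and the $\lambda$-connection of $m'$
  is $D_\lambda+b+\lambda b^\dagger$. After a small unitary gauge
  transformation, we may assume the Coulomb condition that $(D'')^*b$
  is Hermitian. Indeed, the linearization of its skew-Hermitian part
  in the direction of a skew-Hermitian $u\perp\bH^0$ is $\Delta u$,
  and the implicit function theorem applies. Let $\eps=\|b\|$. The
  constants below depend only on $m$ and $\D$.

  Flatness for all $\lambda$ means that
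  \begin{equation}\label{eq:three}
    D''b=-\tfrac12[b,b],\qquad D'b+D''b^\dagger=-[b,b^\dagger],\qquad
    D'b^\dagger=-\tfrac12[b^\dagger,b^\dagger].
  \end{equation}
  By \eqref{eq:real} and the Coulomb condition, the second equation
  gives $2i(D'')^*b=-\Lambda[b,b^\dagger]$. So both $D''b$ and
  $(D'')^*b$ are $O(\eps^2)$. With $y=Hb$, the elliptic estimate
  yields
  \[
    \|b-y\|=O(\eps^2).
  \]
  In particular, $|y|$ is comparable to $\eps$ when $\eps$ is
  small. The left sides of \eqref{eq:three} have no harmonic part, and
  therefore
  \begin{equation}\label{eq:cubic}
    H[y,y],\quad H[y,y^\dagger],\quad H[y^\dagger,y^\dagger]
    \qquad\text{are}\quad O(\eps^3).
  \end{equation}
  Put $z=y+\lambda y^\dagger\in\bH^1$. Then
  $|z|^2=(1+|\lambda|^2)|y|^2$ and
  $z^\dagger=y^\dagger-\bar\lambda y$. By \eqref{eq:cubic},
  $H[z,z^\dagger]=O(\eps^3)$.

  We have $b+\lambda b^\dagger=z+O(\eps^2)$ and $T_\lambda(0,z)=z$. By
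  Lemma~\ref{lem:slice}, the $\lambda$-connection of $m'$ is gauge
  equivalent to $D_\lambda+a'$ with $(D'')^*a'=0$ and
  $a'=z+O(\eps^2)$. By Lemma~\ref{lem:kuranishi}(2),
  $a'=\alpha(x_\lambda)$ with $x_\lambda=z+O(\eps^2)$ in $Z$. The
  total gauge transformation relates two smooth
  $\bar\partial$-operators, so it is smooth, and
  $\sigma(m',\lambda)=\bar\kappa([x_\lambda],\lambda)$. Finally,
  $|x_\lambda|$ is comparable to $\eps$, while
  $H[x_\lambda,x_\lambda^\dagger]=O(\eps^3)$. For small $\eps$,
  Lemma~\ref{lem:kempfness} shows that $|x_\lambda|_S$ is comparable
  to $\eps$.
\end{proof}

\section{Stability of twistor lines}\label{sec:twistor}
We begin with the topological triviality of $M$ (see
\cite[\S4]{Sim97}). For completeness, we derive it from
Theorem~\ref{thm:known}.
\begin{proposition}\label{prop:homeo}
  The map $\sigma\colon M_0\times\C\to M$ is a homeomorphism.
\end{proposition}
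\begin{proof}
  Continuity follows from Proposition~\ref{prop:harnack}. Suppose that
  $\sigma(m,\lambda)=\sigma(m',\lambda)$. The two
  $\lambda$-connections are polystable, hence isomorphic. By
  \eqref{eq:laplace}, applied to $\Hom(E,E')$, the isomorphism also
  intertwines the operators $D''$. So $m=m'$.

  For surjectivity, let $(P,D)$ be a polystable $\lambda$-connection
  with $\lambda\neq0$. By Theorem~\ref{thm:known}(3),
  $D=D''+\lambda D'$ for a harmonic structure on $E$. The reductive
  group $G$ is the stabilizer of a vector in a representation of
  $GL_n$, so the reduction $P$ is defined by a $D$-parallel tensor. By
  \eqref{eq:laplace}, $D''+D'$ kills this tensor. It is thus a
  polystable flat connection on $P$, and comes from a harmonic
  $G$-bundle $m$ by Theorem~\ref{thm:known}(2). Applying
  \eqref{eq:laplace} to the identity of $E$, we see that $m$ has the
  same operators $D''$ and $D'$. Hence $[P,D]=\sigma(m,\lambda)$.

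  It remains to prove that $\sigma$ is open. Fix $m$ and a closed disc
  $\D_1$ centered at $0$. Take a chart $Y\times\D$ along the twistor
  line of $m$ with $\D_1\subset\D$, and identify $Y$ with the open
  subset $\bar\kappa(Y\times\{0\})$ of $M_0$. Let $N\subset Y$ be a
  small compact semialgebraic neighborhood of $m$, with frontier
  $\partial N$. On $N\times\D_1$ we can write
  $\sigma(y,\lambda)=\bar\kappa(s_\lambda(y),\lambda)$, where
  $s_\lambda\colon N\to Y$ is injective and fixes $m$, and $s_0$ is the
  inclusion. By compactness, some open neighborhood $Y'\subset N$ of
  $m$ misses $s_\lambda(\partial N)$ for all $\lambda\in\D_1$. Let
  $y\in Y'$ be a smooth point of the reduced space $Y$. The
  fundamental class of the irreducible component through $y$ gives an
  element of $H_*(N,\partial N)$ whose image under $s_0$ in
  $H_*(Y,Y\setminus\{y\})$ is nonzero. By homotopy invariance, the
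  same holds for $s_\lambda$, so $y\in s_\lambda(N)$. Smooth points
  are dense and $s_\lambda(N)$ is compact. Hence
  $Y'\subset s_\lambda(N)$ for all $\lambda\in\D_1$. As $N$ is
  arbitrarily small, $\sigma$ is open.
\end{proof}

Embed $M$ as a closed subscheme of a Zariski open subset $W$ of a
projective space. We regard the Zariski tangent spaces $T_pM$ as
subspaces of $T_pW$, with the Fubini--Study norm. A $C^1$-curve in $M$
means a $C^1$-curve in $W$ with image in $M$. For $p=\sigma(m,\lambda)$,
define
\[
  q(p)=m\in M_0,\qquad
  \tau(p)=\frac{\partial\sigma}{\partial\lambda}(m,\lambda)\in T_pM.
\]
Then $d\lambda(\tau)=1$. Both $q$ and $\tau$ are continuous, by
Proposition~\ref{prop:homeo} and the Cauchy integral formula.
\begin{proposition}\label{prop:unique}
  Let $c\in\C$, and let $\gamma$ be a $C^1$-curve in $M$ with
  $\gamma'=c\,\tau(\gamma)$. Then $q\circ\gamma$ is constant.
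\end{proposition}
\begin{proof}
  Let $\gamma(t_0)=\sigma(m,\lambda_0)$. It suffices to show that
  $q\gamma(t)=m$ for $t$ near $t_0$. Take a chart $Y\times\D$ along
  the twistor line of $m$, with $\D$ centered at $\lambda_0$, and
  regard $I_j$ and $|\cdot|_S$ as functions on its image. By
  Proposition~\ref{prop:harnack}, for $m'$ near $m$ the disc
  $\sigma(m',\D)$ lies in the chart, and
  \[
    \sup_{\lambda'\in\D}|I_j(\sigma(m',\lambda'))|
    \leq\bigl(C^2|\sigma(m',\lambda)|_S\bigr)^{d_j}
    \qquad\text{for all }\lambda\in\D.
  \]
  The function $I_j(\sigma(m',\cdot))$ is holomorphic. By the Cauchy
  estimate and the openness of $\sigma$, there is $C_1$ such that
  \[
    |dI_j(\tau(p))|\leq C_1|p|_S^{d_j}
  \]
  for all $p$ near $\sigma(m,\lambda_0)$. Let $d=\prod_jd_j$ and
  $\psi=\sum_j|I_j|^{2d/d_j}$. Then $\psi\circ\gamma$ is of class
  $C^1$, and near $t_0$ we have
  \[
    |(\psi\circ\gamma)'|\leq C_2|\gamma|_S^{2d}\leq C_2\,\psi\circ\gamma.
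  \]
  Since $\psi(\gamma(t_0))=0$, Gr\"onwall's inequality shows that
  $\psi\circ\gamma$ vanishes near $t_0$. The zero set of $\psi$ is the
  twistor line of $m$.
\end{proof}

Fix a metric $\dist$ on $M_0$ that induces its topology and has
compact closed balls. For example, we may pull back a Euclidean metric
from the affine variety $M_\Bet$.
\begin{proposition}\label{prop:stable}
  For every continuous function $\eps\colon M_0\to(0,1]$, there is a
  continuous function $\delta\colon M\to(0,\infty)$ with the following
  property. Let $|c|=1$, and let $\gamma\colon[t_0,t_1]\to M$ be a
  $C^1$-curve such that
  \[
    \lambda(\gamma(t))=ct,\qquad
    |\gamma'(t)-c\,\tau(\gamma(t))|\leq\delta(\gamma(t)).
  \]
  Then $\dist(q\gamma(t),q\gamma(t_0))<\eps(q\gamma(t_0))$ for all
  $t$.
\end{proposition}
\begin{proof}
  We first claim that, for every compact $L\subset M$ and $\eta>0$,
  there is $\delta(L,\eta)>0$ with the following property. If $|c|=1$
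  and a curve in $L$, defined on an interval of length at most $1$,
  satisfies $|\gamma'-c\tau(\gamma)|\leq\delta(L,\eta)$, then the
  image of $q\gamma$ has diameter less than $\eta$. If not, take
  counterexamples with errors tending to $0$, and reparametrize them
  affinely by $[0,1]$. Their derivatives are uniformly bounded, so a
  subsequence converges uniformly. Since $\tau$ is continuous, a
  further subsequence converges in $C^1$ to a solution of
  $\gamma'=c'\tau(\gamma)$ for some constant $c'$. The image of
  $q\gamma$ has diameter at least $\eta$, which contradicts
  Proposition~\ref{prop:unique}.

  Let $\ell$ be the distance from a fixed point of $M_0$. For integers
  $j,n\geq0$, let $\eps_j\in(0,1]$ be a lower bound for $\eps$ on
  $\{j\leq\ell\leq j+1\}$, and put
  \[
    L_{j,n}=\sigma\bigl(\{j-1\leq\ell\leq j+2\}\times
    \{n\leq|\lambda|\leq n+1\}\bigr).
  \]
  These compact sets form a locally finite family. So there is a
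  continuous $\delta>0$ that is at most
  $\delta(L_{j,n},2^{-n-3}\eps_j)$ on each $L_{j,n}$.

  Let $\gamma$ be as in the statement, with
  $j\leq\ell(q\gamma(t_0))\leq j+1$. Suppose that
  $\dist(q\gamma(t),q\gamma(t_0))$ reaches $\eps_j$ for the first time
  at $t_*$. Cut $[t_0,t_*]$ at the integers. Each piece is mapped into
  some $L_{j,n}$, and each $n$ is needed for at most two pieces. Hence
  \[
    \dist(q\gamma(t_*),q\gamma(t_0))\leq
    2\sum_{n\geq0}2^{-n-3}\eps_j=\eps_j/2,
  \]
  a contradiction.
\end{proof}

\section{Gluing vector fields}\label{sec:gluing}
\subsection{Invariant vector fields}
Let $\mathscr D$ be the coherent sheaf of $\C$-linear derivations of
$\sO_R$, and put $\sT=(\pi_*\mathscr D)^G$. Since $\pi$ is a good
quotient, $\sT$ is a coherent algebraic sheaf on $M$. A local section
$\xi$ of $\sT$ preserves $\sO_M=(\pi_*\sO_R)^G$. We write $\xi^M$ for
the induced derivation and $\xi^M(p)\in T_pM$ for its value at $p$.
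\begin{lemma}\label{lem:pointwise}
  Let $U\subset M$ be an affine open set and $p\in U$. Then there is
  $\xi\in\sT(U)$ with $\xi^M(p)=\tau(p)$.
\end{lemma}
\begin{proof}
  Write $p=\sigma(m,\lambda_0)$ and $r=\kappa([1,0],\lambda_0)$. By
  Proposition~\ref{prop:chart}(1), the invariant vector field
  $\partial/\partial\lambda$ on $(G\times^SZ)\times\C$ gives a germ
  $\zeta$ of a holomorphic derivation at $r$. This germ is fixed by
  $S$, the stabilizer of $r$. The sheaf $\mathscr D$ and its
  analytification have the same fiber at $r$. So the class of $\zeta$
  in this fiber defines a $G$-invariant algebraic section of the
  restriction of $\mathscr D$ to the orbit $Gr\cong G/S$.

  The orbit is closed in the affine scheme $\pi^{-1}(U)$, so
  restriction of sections of $\mathscr D$ to it is surjective. As $G$
  is reductive, restriction is also surjective on invariant
  sections. We obtain $\xi\in\sT(U)$ with the same value at $r$ as
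  $\zeta$. This value is the velocity of
  $\lambda\mapsto\kappa([1,0],\lambda)$, and $\pi$ maps it to
  $\tau(p)$.
\end{proof}

Let $\mathscr C^\omega_M$ be the sheaf of complex-valued real-analytic
functions on $M$. By an \emph{admissible field} we mean a global
section $\xi$ of $\mathscr C^\omega_M\otimes_{\sO_M}\sT$. Locally on
$M$, it is a finite sum $\sum_ah_a\xi_a$, where the $h_a$ are
real-analytic functions and the $\xi_a$ are algebraic sections of
$\sT$. It acts as a $G$-invariant derivation on the real-analytic
functions of $R$, killing the antiholomorphic ones. In the same way,
$\xi^M=\sum_ah_a\xi_a^M$ acts on $\mathscr C^\omega_M$.
\begin{proposition}\label{prop:field}
  For every continuous $\delta\colon M\to(0,\infty)$, there is an
  admissible field $\xi$ such that $\xi(\lambda)=1$ and
  $|\xi^M-\tau|<\delta$.
\end{proposition}
\begin{proof}
  Let $z_0,\dots,z_N$ be the homogeneous coordinates on $W$. For some
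  $l>0$, the twist $\sT(l)$ is generated by finitely many global
  sections $\eta_i$. The expressions
  \[
    \frac{\bar z_j^{\,l}\,\eta_i}{|z_0|^{2l}+\dots+|z_N|^{2l}}
  \]
  are admissible fields, which we list as $v_1,\dots,v_e$. Where
  $z_j\neq0$, the displayed field is a positive function times
  $\eta_i/z_j^l$, and the sections $\eta_i/z_j^l$ generate $\sT$
  there. By Lemma~\ref{lem:pointwise}, $\tau(p)$ is a linear
  combination of the vectors $v_a^M(p)$ for every $p$.

  Since $\tau$ is continuous and $d\lambda(\tau)=1$, there is a
  continuous $\delta_1>0$ on $M$ such that, for $w\in T_pM$,
  \[
    |w-\tau(p)|<\delta_1(p)\quad\Longrightarrow\quad
    d\lambda(w)\neq0\ \text{ and }\
    \Bigl|\frac{w}{d\lambda(w)}-\tau(p)\Bigr|<\delta(p).
  \]
  The set
  \[
    \Bigl\{(p,h)\in M\times\C^e\colon
    \Bigl|\sum_ah_av_a^M(p)-\tau(p)\Bigr|<\delta_1(p)\Bigr\}
  \]
  is open, and its fibers over $M$ are nonempty and convex. By a
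  partition of unity, it contains the graph of a continuous map
  $h\colon M\to\C^e$. A real-analytic embedding of the projective
  space in a Euclidean space realizes $M$ as a closed subset of an open
  set there. On such an open set, continuous functions can be
  approximated by real-analytic ones within any positive continuous
  error \cite[Lemma 6]{Whi}. Together with Tietze's extension theorem,
  this allows us to take $h$ real-analytic. Put $v=\sum_ah_av_a$. Then
  $v(\lambda)$ is an invertible section of $\mathscr C^\omega_M$, and
  $\xi=v/v(\lambda)$ has the required properties.
\end{proof}

\subsection{Integration}
A real derivation of a real-analytic space has a unique local flow by
automorphisms, which depends analytically on parameters. Indeed, it
extends locally to an ambient vector field that preserves the defining
ideal. Generators of the ideal, composed with the ambient flow, satisfy
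a linear differential system, so the flow preserves the ideal. Its
Taylor expansion in time shows that the induced flow does not depend
on the extension.

For an admissible field $\xi$, the \emph{flow of $\xi$} means the flow
of the real derivation $\xi+\bar\xi$ on $R$, and similarly for $\xi^M$
on $M$. Along an integral curve, the derivative of a holomorphic
function $w$ is $\xi(w)$. The flow of $\xi$ commutes with $G$ and
covers the flow of $\xi^M$.
\begin{lemma}\label{lem:lift}
  Let $\xi$ be an admissible field and $\gamma\colon[t_0,t_1]\to M$ an
  integral curve of $\xi^M$. Then the flow of $\xi$ starting in
  $\pi^{-1}(\gamma(t_0))$ exists up to time $t_1$. It induces an
  algebraic isomorphism of reduced fibers
  $\pi^{-1}(\gamma(t_0))\to\pi^{-1}(\gamma(t_1))$.
\end{lemma}
\begin{proof}
  After subdividing the interval, we may assume that $\gamma$ lies in
  an affine open set $U$, and that $\xi=\sum_ah_a\xi_a$ near its image,
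  with $\xi_a\in\sT(U)$. Choose finitely many generators of the algebra
  $\sO(\pi^{-1}U)$. They lie in a finite sum $V$ of $G$-isotypic
  components. By Hilbert's finiteness theorem, $V$ is a finitely
  generated $\sO(U)$-module. Enlarge the chosen set to a set of module
  generators $w_1,\dots,w_s$ of $V$. Then
  $w=(w_1,\dots,w_s)\colon\pi^{-1}(U)\to\C^s$ is a closed embedding.

  Each $\xi_a$ is a $G$-equivariant linear operator on
  $\sO(\pi^{-1}U)$, so it preserves $V$. Hence $\xi_aw=C_aw$ for a
  matrix $C_a$ with entries in $\sO(U)$. An integral curve $r(t)$ over
  $\gamma$ therefore satisfies
  \[
    \frac{d}{dt}w(r(t))=\Bigl(\sum_ah_a(\gamma(t))\,C_a(\gamma(t))\Bigr)w(r(t)).
  \]
  This is a linear equation whose coefficients are continuous and
  depend only on $\gamma$. So $r(t)$ remains in a compact subset of
  $\pi^{-1}(U)$, and it exists on the whole interval. The map between
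  the fibers is the restriction of a linear automorphism of $\C^s$. Its
  inverse is obtained by reversing time.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:hodge}]
  Choose a continuous $\eps\colon M_0\to(0,1]$ such that
  $(m,m')\in\sU$ whenever $\dist(m,m')<\eps(m)$. Take $\delta$ from
  Proposition~\ref{prop:stable} and $\xi$ from
  Proposition~\ref{prop:field}.

  Let $|c|=1$, and let $\gamma$ be an integral curve of $c\xi^M$ with
  $\lambda(\gamma(t_0))=ct_0$ for some $t_0\in\R$. Since
  $\xi(\lambda)=1$, we have $\lambda(\gamma(t))=ct$. By
  Proposition~\ref{prop:stable}, $q\gamma(t)$ remains within distance
  $1$ of $q\gamma(t_0)$ for $t\geq t_0$. Thus $\gamma$ stays in a
  compact set on bounded time intervals, and it exists for all
  $t\geq t_0$. By Lemma~\ref{lem:lift}, so do the integral curves of
  $c\xi$ above it.

  After rescaling time, we conclude that the following two maps are
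  defined everywhere:
  \begin{align*}
    F&\colon R_0\times\C\to R,&
    F(r,\mu)&=\mathrm{Fl}_{\mu\xi}(r),\\
    F'&\colon R\to R_0\times\C,&
    F'(r)&=\bigl(\mathrm{Fl}_{-\mu\xi}(r),\,\mu\bigr)\big|_{\mu=\lambda(r)}.
  \end{align*}
  Here $\mathrm{Fl}_{\mu\xi}$ is the time-one flow of $\mu\xi$, with
  $\mu\in\C$ a parameter. The identity
  $\lambda\circ\mathrm{Fl}_{\mu\xi}=\lambda+\mu$ holds in the structure
  sheaf. So $F$ and $F'$ are real-analytic morphisms over $\C$, and
  they are inverse to each other. They are equivariant because $\xi$ is
  invariant. The flow of $\xi^M$ defines $f$ in the same way, which
  gives (1). Statement (2) is the conclusion of
  Proposition~\ref{prop:stable} with $t_0=0$, and (3) follows from
  Lemma~\ref{lem:lift}. This proves Theorem~\ref{thm:hodge}. Composing
  $F_1$ with the biholomorphism $R_1\cong R_\Bet$ gives
  Theorem~\ref{thm:main}.
\end{proof}

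\begin{proof}[Proof of Corollary~\ref{cor:intro}]
  The maps $F_1$ and $f_1$ give (1), (3) and the isomorphisms in
  (2). If $\widetilde F$ is another trivialization as in
  Theorem~\ref{thm:hodge}, then
  $t\mapsto\widetilde F_1\widetilde F_t^{-1}F_t$ is an equivariant
  isotopy from $\widetilde F_1$ to $F_1$. So the isomorphisms in (2) do
  not depend on choices.

  A pointed morphism $\widetilde X\to X$ and a homomorphism
  $G\to\widetilde G$ preserve semistability with vanishing Chern
  classes \cite{Sim92,Sim94b}. They thus induce an equivariant map
  $\varphi\colon R\to\widetilde R$ over $\C$. If $\widetilde F$ now
  trivializes $\widetilde R$, then
  $t\mapsto\widetilde F_1\widetilde F_t^{-1}\varphi F_t$ is an
  equivariant homotopy from $\widetilde F_1\varphi$ to $\varphi F_1$.
  This proves naturality.
\end{proof}

\section{The obstruction to lifting the nonabelian Hodge
  homeomorphism}\label{sec:nolift}
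In this section $b_1(X)>0$ and $G$ is not a torus. We compare the
limits of the fibers of $\pi$ along two real rays that end at the
trivial object. We will see that these limits agree on the Dolbeault
side and differ on the Betti side.

Fix a holomorphic $1$-form $\omega\neq0$ on $X$. Let $B=TU$ be a Borel
subgroup, with unipotent radical $U$, such that $T\cap K$ is a maximal
torus of $K$. Let $h$ be the sum of the positive coroots, and let $e$
be a sum of nonzero root vectors, one for each simple root. Then
$h=h^*$ and $[h,e]=2e$, and every root takes a nonzero real value on
$h$.

For $t\in\C$, let $m_t\in M_\Dol$ be the class of the trivial bundle
with Higgs field $th\omega$. The map $t\mapsto m_t$ is algebraic, and
$m_t\neq m_0$ for $t\neq0$. With the product connection, these Higgs
bundles are harmonic. Hence
\[
  \Psi(m_t)=[\rho_t],\qquad \rho_t(\gamma)=\exp(u_t(\gamma)h),\qquad
  u_t(\gamma)=-\int_\gamma(t\omega+\bar t\bar\omega).
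\]
Note that $u_t\in H^1(X,\R)$ is real linear in $t$. For
$\zeta\in\C^*$, define
\[
  L^\Dol_\zeta=\pi^{-1}(m_0)\cap
  \overline{\textstyle\bigcup_{0<s\leq1}\pi^{-1}(m_{s\zeta})}\subset R_\Dol.
\]
Define $L^\Bet_\zeta\subset R_\Bet$ by the same formula with
$\Psi(m_t)$ in place of $m_t$. Thus these sets consist of the limits of
sequences that lie over $m_{s_n\zeta}$, respectively
$\Psi(m_{s_n\zeta})$, with $s_n\to0^+$.

\begin{lemma}\label{lem:dol}
  The set $L^\Dol_\zeta$ does not depend on $\zeta$.
\end{lemma}
\begin{proof}
  Consider the algebraic set
  $V=\{(r,t)\in R_\Dol\times\C\colon\pi(r)=m_t\}$. If
  $r\in L^\Dol_\zeta$, then $(r,0)$ lies on an irreducible component of
  $V$ on which $t$ is not constant. A nonconstant regular function on
  an irreducible variety is open in the classical topology. So $t$
  takes all sufficiently small values on each neighborhood of $(r,0)$,
  and $r\in L^\Dol_{\zeta'}$ for every $\zeta'$.
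\end{proof}

\begin{lemma}\label{lem:betti}
  The representation $\rho=\exp(u_1e)$ lies in $L^\Bet_1$ but not in
  $L^\Bet_i$.
\end{lemma}
\begin{proof}
  For $s>0$, the element $e+sh$ is conjugate to $sh$. So
  $\exp(u_1(e+sh))$ is conjugate to $\rho_s$, and $\rho\in L^\Bet_1$.

  Suppose that $\varrho_n\to\rho$ with
  $\pi(\varrho_n)=[\rho_{is_n}]$ and $s_n\to0^+$. The orbit of
  $\rho_{is_n}$ is closed. By the Hilbert--Mumford criterion
  \cite[Theorem 1.4]{Kem}, some conjugate of $\varrho_n$ degenerates to
  $\rho_{is_n}$ under a one-parameter subgroup $\nu$. Then $\nu$
  centralizes $\exp(ah)$ for some real $a\neq0$, so $\nu$ takes values
  in $T$. The unipotent subgroup contracted by $\nu$ lies in a Borel
  subgroup containing $T$. Hence there are $g_n\in G$ and an element
  $w_n$ of the Weyl group such that $g_n\varrho_ng_n^{-1}$ takes values
  in $B$ and is congruent to $\exp(s_nu_i\,w_n(h))$ modulo $U$.

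  Conjugation by $B$ preserves these properties, and $G=BK$. So we may
  take $g_n\in K$. Passing to a subsequence, we may assume that $w_n=w$
  and $g_n\to g$. Then $g_n\varrho_ng_n^{-1}$ converges to
  $\exp(u_1e')$, where $e'=\Ad(g)e$ lies in the Lie algebra of
  $U$. Since $e'$ is regular nilpotent, its component in each simple
  root space is nonzero \cite[Theorem 5.3]{Kos}.

  Fix a simple root $\beta$. Dividing $U$ by the other positive root
  subgroups gives a homomorphism $B\to\C\rtimes\C^*$ that restricts to
  $\beta$ on $T$. The $\C$-component $c_n$ of the image of
  $g_n\varrho_ng_n^{-1}$ satisfies
  \[
    c_n(\gamma\gamma')=c_n(\gamma)+\exp(s_nb\,u_i(\gamma))\,c_n(\gamma'),
    \qquad b=\beta(w(h))\neq0,
  \]
  and $c_n\to c\,u_1$ pointwise, with $c\neq0$. It follows that
  \[
    \frac{c_n(\gamma\gamma')-c_n(\gamma)-c_n(\gamma')}{s_n}
    \longrightarrow bc\,u_i(\gamma)u_1(\gamma').
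  \]
  The left side is a coboundary, so it vanishes on every $2$-cycle of
  the group $\pi_1(X,o)$. Cycles are finite sums, so the same is true
  of the limit. Therefore $u_i\cup u_1=0$ in group cohomology, and
  hence in $H^2(X,\C)$. But this class is represented by
  $2i\,\omega\wedge\bar\omega$, which has positive integral against
  $\omega_X^{\dim X-1}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nolift}]
  The projections to the orbit spaces are open, so they commute with
  taking closures of invariant sets. Thus a homeomorphism
  $R_\Dol/G\to R_\Bet/G$ that induces $\Psi$ maps $L^\Dol_\zeta/G$ onto
  $L^\Bet_\zeta/G$ for every $\zeta$. By Lemma~\ref{lem:dol}, we would
  have $L^\Bet_1=L^\Bet_i$, contradicting Lemma~\ref{lem:betti}. An
  isomorphism of topological quotient stacks induces a homeomorphism of
  the orbit spaces, so the second assertion follows.
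\end{proof}

We end with two remarks. The first shows that the isomorphisms of
Theorem~\ref{thm:main} cannot come from an additive functor. The second
justifies the comment after Corollary~\ref{cor:intro}.
\begin{remark}
  There are no equivariant homeomorphisms
  $F^{(n)}\colon R_\Dol\to R_\Bet$ for $GL_n$, $n=1,2$, that commute
  with direct sums of framed objects. Suppose there were. Let $L_a$ be
  the trivial line bundle with operator $\bar\partial+a\bar\omega$ and
  zero Higgs field. Fix $\gamma\in\pi_1(X,o)$ and put
  $\chi(a)=F^{(1)}(L_a)(\gamma)$. For $z\neq0$, diagonalization and
  equivariance show that
  \[
    F^{(2)}\Bigl(\bar\partial+
    \begin{pmatrix}a+z&1\\0&a\end{pmatrix}\bar\omega\Bigr)(\gamma)=
    \begin{pmatrix}\chi(a+z)&\frac{\chi(a+z)-\chi(a)}{z}\\0&\chi(a)\end{pmatrix}.
  \]
  The left side is continuous at $z=0$, so $\chi$ is an entire
  function. It is bounded because $\mathrm{Pic}^0(X)$ is compact. Hence
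  $\chi$ is constant for every $\gamma$, and $F^{(1)}$ is not
  injective.
\end{remark}

\begin{remark}\label{rem:nondiff}
  Let $G=SL_2$. The Higgs fields
  $\left(\begin{smallmatrix}0&1\\s&0\end{smallmatrix}\right)\omega$ on
  the trivial bundle define a holomorphic curve in $M_\Dol$, whose
  value at $s=t^2$ is $m_t$. Choose $\gamma$ with
  $a=\int_\gamma\omega\neq0$. The trace of $\Psi(m_t)$ on $\gamma$ is
  \[
    2\cosh(ta+\bar t\bar a)=2+2\operatorname{Re}(sa^2)+2|a|^2|s|+O(|s|^2),
  \]
  which is not differentiable in $s$ at $0$.
\end{remark}

\end{document}
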